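\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\mc}{\mathsf{c}}
\newcommand{\bT}{\mathbf{T}}
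\newcommand{\bR}{\mathbf{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\title{Primes from sums of two squares and seven missing digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cA$ be the set of positive integers whose decimal expansions avoid any seven given digits. We obtain an asymptotic formula for the number of primes $p=m^2+\ell^2$ with $\ell\in\cA$. Pratt had done this for three missing digits. In base $g$ our formula holds when at least $g^{2/5}$ digits are allowed, and $g^{3/8}$ digits give a lower bound of the expected order.

The new ingredient is a Type II estimate, which uses a small prime factor of $\ell$ and changes of variables by integer matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

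How much may one prescribe about an integer $\ell$ and still find primes of the form $m^2+\ell^2$? If nothing is prescribed, the answer goes back to Fermat and Euler. If $\ell$ is fixed, the question is one of Landau's problems. Between these extremes one confines $\ell$ to a thin set, and progress is measured by how thin the set can be.

Fouvry and Iwaniec \cite{FoI} treated sets of density $(\log Y)^{-A}$ in $[1,Y]$, such as the primes. Friedlander and Iwaniec \cite{FI} took $\ell$ to be a square, and Heath-Brown and Li \cite{HBL} took it to be the square of a prime. Merikoski found a lower bound of the right order for $\ell=y^2+1$ \cite{Mer1}. He later gave an asymptotic formula for very general sets with $Y^{4/5+\epsilon}$ elements of size $Y$ \cite{Mer2}.

Restrictions on digits give thin sets with no algebraic structure. Fix a base $g\ge2$ and a set $\cD\subset\{0,\dots,g-1\}$ of at least two digits. Let $\cA$ be the set of positive integers all of whose base $g$ digits lie in $\cD$, and put
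\[
\gamma=\frac{\log|\cD|}{\log g},
\]
so that $\cA$ has $\asymp Y^\gamma$ elements up to $Y$. Following Maynard's work \cite{May} on primes with a missing digit, Pratt \cite{Pratt} proved an asymptotic formula for
\[
\mathop{\sum\sum}_{\substack{m^2+\ell^2\le x\\(\ell,\Pi)=1}}\one_\cA(\ell)\Lambda(m^2+\ell^2),\qquad \Pi=\prod_{p\le P}p,
\]
when $g=10$, $|\cD|\ge7$, and $(\log\log x)^4\le\log P\le\sqrt{\log x}/\log\log x$. Merikoski's exponent $4/5$ also calls for seven decimal digits.

We show that three decimal digits are enough. Let $\chi$ be the nonprincipal character modulo $4$, and write
\[
\psi_\ell(x)=\sum_{\substack{m\in\Z\\ m^2+\ell^2\le x}}\Lambda(m^2+\ell^2),\qquad
\fS(\ell)=\prod_{p\nmid\ell}\Big(1-\frac{\chi(p)}{p-1}\Big).
\]

\begin{theorem}\label{thm:main}
Suppose that $|\cD|\ge g^{2/5}$; in base $10$ this allows any seven digits to be missing. Then, as $x\to\infty$,
\[
\mathop{\sum\sum}_{m^2+\ell^2\le x}\one_\cA(\ell)\Lambda(m^2+\ell^2)=(1+o(1))\mathop{\sum\sum}_{m^2+\ell^2\le x}\one_\cA(\ell)\fS(\ell)\asymp x^{\frac12+\frac\gamma2}.
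\]
More precisely, if $P=1$ or $\log x\le P\le\exp(\sqrt{\log x})$, then
\begin{equation}\label{eq:main}
\sum_{\substack{\ell\in\cA,\ \ell\le\sqrt x\\(\ell,\Pi)=1}}\Big|\psi_\ell(x)-2\fS(\ell)\sqrt{x-\ell^2}\Big|=o\Big(\frac{x^{\frac12+\frac\gamma2}}{\log 2P}\Big).
\end{equation}
\end{theorem}

\begin{rmk}
With three decimal digits the primes lie in a set of at most $x^{0.7386}$ integers. The corresponding exponents are $0.9225\ldots$ in \cite{Pratt} and $3/4$ in \cite{FI}. On the other hand, Pratt saves any power of $\log x$ in his error term, while our saving is an ineffective $o(1)$.
\end{rmk}

A lower bound survives somewhat further, for instance with any two digits in base $6$.

\begin{theorem}\label{thm:lower}
Suppose that $|\cD|\ge g^{3/8}$. Then $\psi_\ell(x)\ge\frac15\fS(\ell)\sqrt{x-\ell^2}$ for all but $o(x^{\gamma/2})$ of the $\ell\in\cA$ with $\ell\le\sqrt x$. The number of primes $m^2+\ell^2\le x$ with $\ell\in\cA$ is $\asymp x^{\frac12+\frac\gamma2}/\log x$.
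\end{theorem}

We use little about digits. Consider sets of integers $\cC\subset[0,Y]$, with $Y$ tending to infinity along some sequence, and put
\[
B=|\cC|,\qquad E(q)=\max_r\Big|\#\{\ell\in\cC:\ell\equiv r\ (q)\}-\frac Bq\Big|.
\]
For any $0<\gamma\le1$, call these sets \emph{$\gamma$-regular} if $B\gg Y^\gamma$ and there are fixed $\kappa>0$ and $q_0\ge1$ such that
\begin{align}
\#\{\ell\in\cC:d\mid\ell\}&\ll Bd^{-\gamma}&&\text{for all }d\le Y,\label{eq:R1}\\
\sum_{\substack{q\le Y^\kappa\\(q,q_0)=1}}\tau(q)^AE(q)&\ll_AB(\log Y)^{-A}&&\text{for all }A>0.\label{eq:R2}
\end{align}

\begin{theorem}\label{thm:general}
Let $\cC$ be $\gamma$-regular, let $x\asymp Y^2$, and fix $\epsilon>0$. For all but $o(B)$ of the $\ell\in\cC$ with $\epsilon\le\ell/\sqrt x\le1-\epsilon$, the ratio of $\psi_\ell(x)$ to $2\fS(\ell)\sqrt{x-\ell^2}$ lies in $[1-\epsilon,1+\epsilon]$ if $\gamma\ge2/5$, and is at least $1/10$ if $\gamma\ge3/8$.
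\end{theorem}

Our Type I information is that of \cite{FoI,FI}, and our sieve is that of Harman \cite{Har}. As in \cite{FoI,FI}, the Type II sums arise by writing $m+i\ell=\overline wz$ with $|w|^2\asymp M$ and $|z|^2\asymp N\le M$, so that $\ell$ is the determinant of $w$ and $z$. We treat the range
\[
Y^{1+\epsilon}/B\le N\le B^5/Y^{1+\epsilon}.
\]
For $B=Y^\gamma$ it is nonempty when $\gamma>1/3$, and it reaches $\sqrt x$ when $\gamma>2/5$.

After Cauchy--Schwarz, the papers \cite{FI,HBL,Mer1,Mer2,Pratt} count asymptotically the pairs $\ell_1,\ell_2$ satisfying a congruence to a modulus of size $N$. We need only an upper bound for the average of $\tau(\ell_1\ell_4-\ell_2\ell_3)$. When $N\le B^2$ this recovers the trivial bound for the Type II sum, up to logarithms. Two changes of variables do the rest. The first moves an integer matrix from $z$ to $w$. It shortens $z$ at the cost of logarithms only, and so replaces $B^2$ by $B^5/Y$. The second uses a small prime $p\mid\ell$, which puts $w$ and $z$ in the same lattice of index $p$. It turns the trivial bound into an average of correlations of the coefficients under $\SL_2(\mathbb Q)$, and we prove that this average is small.

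The use of a small prime factor of a typical integer is familiar from K\'atai \cite{Kat} and Matom\"aki--Radziwi\l\l\ \cite{MR}. Powers of an operator built from small primes occur in Helfgott--Radziwi\l\l\ \cite{HR}, and in recent work on shifted primes \cite{JLL,OAI}. A second application of Cauchy--Schwarz leading to a $2\times2$ determinant also appears in the work of Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} on primes $n^2+h$.

\begin{rmk}
One would like Theorem \ref{thm:main} for every $\cD$ with at least two elements, and we do not achieve this. In base $10$ the only case left is $|\cD|=2$. There $\gamma<1/3$, our Type II range is empty, and we cannot show that there are infinitely many primes. Below $\gamma=1/3$, even the widest Type I and Type II ranges permitted by the density would not give an asymptotic formula (see \cite[Theorem 2.2]{FM}).
\end{rmk}

We put $L=\log x$ and $e(t)=e^{2\pi it}$, and $n\sim N$ means $N<n\le2N$. Implied constants may depend on all fixed parameters, unless the dependence on a parameter is displayed. We write $f\lessapprox h$ for $f\ll L^{O(1)}h$, and $f\ll hL^{-\infty}$ if $f\ll_AhL^{-A}$ for every $A$. We let $\one(n,z)$ be $1$ if $n$ is a positive integer with no prime factor less than $z$, and $0$ otherwise.

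We identify $\Z[i]$ with $\Z^2$ and write $[w,z]=\operatorname{Im}(\overline wz)=\det(w,z)$. An integer vector is primitive if its coordinates are coprime. The covolume of a lattice $\fL$ is $\det\fL$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For real $t$, the distance to $\Z$ is $\|t\|$.

\section{Initial reductions and outline}\label{sec:outline}

Digits enter only through the following lemma.

\begin{lemma}\label{lem:digits}
The sets $\cC_j=\{\sum_{0\le i<j}d_ig^i:d_i\in\cD\}$ are $\gamma$-regular, with $Y=g^j$ and $\gamma=\log|\cD|/\log g$.
\end{lemma}

In the setting of Theorem \ref{thm:general}, call $\ell\in\cC$ \emph{exceptional} if $\epsilon\le\ell/\sqrt x\le1-\epsilon$ and the conclusion fails for $\ell$.

\begin{proposition}\label{prop:exc}
There is $\eta>0$ with the following property. Fix $0<\eta_1<\eta$ and $A>0$, and let $\cP$ be the set of primes in $[Y^{\eta_1},Y^\eta]$. Then only $O(BL^{-A})$ exceptional $\ell$ have a prime factor in $\cP$.
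\end{proposition}

Let us deduce the three theorems. By \eqref{eq:R2} and an upper-bound sieve, the number of $\ell\in\cC$ coprime to $\Pi$ with no prime factor in $\cP$ is $\ll\eta_1B/(\eta\log2P)$ for large $x$. Since $\eta_1$ is arbitrary, only $o(B/\log2P)$ exceptional $\ell$ are coprime to $\Pi$. The case $P=1$ is Theorem \ref{thm:general}.

The elements of $\cA$ with $\epsilon\le\ell/\sqrt x\le1-\epsilon$ lie in $O_\epsilon(1)$ sets $\cC_j$ with $g^j\asymp_\epsilon\sqrt x$, and the last paragraph applies to each of them. The other elements up to $\sqrt x$ are covered by the sets $\cC_j$ with $g^j\ll\epsilon\sqrt x$ and $O(1)$ translates of one such set. As \eqref{eq:R2} is invariant under translation, only $O(\epsilon^\gamma x^{\gamma/2}/\log2P)$ of these are coprime to $\Pi$.

Proper prime powers contribute $O(x^{1/3+o(1)})$ to $\psi_\ell(x)$, since $m^2+\ell^2$ is a square for only $x^{o(1)}$ values of $m$. An upper-bound sieve in $m$ therefore gives $\psi_\ell(x)\ll\fS(\ell)\sqrt x$ uniformly. Also $\fS(\ell)^{\pm1}\ll\prod_{p\mid\ell}(1+1/p)$, whence
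\[
\sum_{\substack{\ell\in\cA,\ \ell\le\sqrt x\\(\ell,\Pi)=1}}\fS(\ell)^{\pm2}\ll\frac{x^{\gamma/2}}{\log2P}.
\]
For $P=1$ this follows from \eqref{eq:R1}, and for $P\ge\log x$ the summand is bounded. Now Cauchy--Schwarz shows that the left side of \eqref{eq:main} is $\ll(\epsilon^{\gamma/2}+o(1))x^{(1+\gamma)/2}/\log2P$ when $\gamma\ge2/5$. It also shows that $\fS(\ell)$ has sum $\asymp x^{\gamma/2}$ over any positive proportion of $\cA\cap[1,\sqrt x]$. Letting $\epsilon\to0$ gives Theorems \ref{thm:main} and \ref{thm:lower}.

It remains to prove Proposition \ref{prop:exc}. We first discard a few elements of $\cC$.

\begin{lemma}\label{lem:prune}
Let $\gamma>1/3$, and let $\eta$ be small in terms of $\gamma$ and $\kappa$. There is a set $\cC^*\subset\cC\setminus\{0\}$, with $|\cC\setminus\cC^*|\ll BL^{-A}$, such that for every $p\in\cP$ the set $\cB=\{b:pb\in\cC^*\}$ satisfies
\begin{equation}\label{eq:prune}
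|\cB|\le\frac{2B}p,\qquad\sum_{\mb}\gcd(\mb)\,\tau(|\det\mb|)^2\lessapprox\Big(\frac Bp\Big)^4.
\end{equation}
Here $\mb$ runs over nonsingular $2\times2$ matrices with entries in $\cB$, and $\gcd(\mb)$ is the greatest common divisor of the entries.
\end{lemma}

Fix $\theta$ with $\max(\frac3{10},\frac{1-\gamma}2)<\theta<\frac13$, and put
\[
\nu=2-6\theta,\qquad\cJ=[\theta,2-5\theta]\cup[5\theta-1,1-\theta].
\]
Since $B\gg x^{\gamma/2}$, we can fix $\delta>0$ so that $2-5\theta+\delta<\frac12$ and, for large $x$,
\begin{equation}\label{eq:delta}
x^{1-\theta+2\delta}\le YB,\qquad Y^{1+\delta}/B\le x^{\theta-2\delta},\qquad x^{2-5\theta+\delta}\le B^5/Y^{1+\delta}.
\end{equation}
We take $\eta<\min(\delta/10,1/300)$, and small enough for Lemma \ref{lem:prune}.

Let $\cE$ be any set of at least $BL^{-A}$ elements of $\cC^*$, each of which satisfies $\epsilon\le\ell/\sqrt x\le1-\epsilon$ and has a prime factor in $\cP$. Fix a smooth $\Phi\ge0$, compactly supported in $(0,\infty)$ and equal to $1$ on $[\epsilon^2,1-\epsilon]$. Define
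\[
a(n)=\Phi\Big(\frac nx\Big)\mathop{\sum\sum}_{\substack{m^2+\ell^2=n\\(m,\ell)=1}}\one_\cE(\ell),\qquad
I_\ell=\int_{\mathbb R}\Phi\Big(\frac{t^2+\ell^2}x\Big)dt,\qquad
\cX=\sum_{\ell\in\cE}\fS(\ell)I_\ell.
\]
Then $I_\ell\asymp Y$ and $\cX\gg YBL^{-A-1}$. We shall prove that
\begin{equation}\label{eq:goal}
c_-(\theta)+o(1)\le\frac L\cX\sum_pa(p)\le c_+(\theta)+o(1),
\end{equation}
where $c_\pm$ depend only on $\theta$, both tend to $1$ as $\theta\to3/10$, and $c_-(\theta)>0.11$ for $\theta$ near $5/16$.

This suffices. Take $\theta$ just above $3/10$ if $\gamma\ge2/5$, and just above $5/16$ otherwise. If Proposition \ref{prop:exc} failed, then for arbitrarily large $x$ we could choose $\cE$ to consist of exceptional $\ell$ whose ratios are all too large, or all too small. Taking for $\Phi$ a close majorant of $\one_{[\epsilon^2,1]}$ in the first case, and a close minorant of $\one_{[0,1]}$ in the second, would contradict \eqref{eq:goal}.

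The rest of the paper is arranged as follows. Section \ref{sec:digits} proves Lemmas \ref{lem:digits} and \ref{lem:prune}, and Section \ref{sec:typeI} supplies the Type I information. In Section \ref{sec:sieve} we state our bilinear estimate, Proposition \ref{prop:bilinear}, and derive \eqref{eq:goal}. Sections \ref{sec:change} and \ref{sec:norms} reduce the bilinear estimate to a bound for correlations. Section \ref{sec:power} reduces this in turn to a problem about lattices in $\Z^4$, which we solve in Section \ref{sec:endgame}. The bound for $c_-(5/16)$ is in Section \ref{sec:lower}.

\section{Digit and divisor exercises}\label{sec:digits}

\begin{proof}[Proof of Lemma \ref{lem:digits}]
If $g^i\le d$, then a multiple of $d$ in $\cC_j$ is determined by its leading $j-i$ digits. This gives \eqref{eq:R1}.

Estimates like \eqref{eq:R2} are due to Konyagin \cite{Kon}; we include a short proof. Let $q_0=g!$, and let $\Delta$ be the difference of two distinct elements of $\cD$. For some $c>0$ we have
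\[
F(t):=\frac1B\Big|\sum_{\ell\in\cC_j}e(\ell t)\Big|\le\exp\Big(-c\sum_{i<j}\|\Delta g^it\|^2\Big).
\]
Let $\mathcal F_Q$ be the set of reduced fractions in $(0,1)$ with denominator $q\sim Q$ coprime to $q_0$. Expanding in additive characters bounds the sum in \eqref{eq:R2} by
\begin{equation}\label{eq:farey}
B(\log Y)^{O_A(1)}\max_{1\le Q\le Y^\kappa}Q^{-1/2}\sum_{t\in\mathcal F_Q}F(t).
\end{equation}
Let $k$ be least with $g^k>4Q^2$, and let $s=\lfloor j/k\rfloor$. Multiplication by $\Delta g^i$ permutes $\mathcal F_Q$ modulo $1$. H\"older's inequality, applied to $s$ blocks of $k$ indices, thus gives
\[
\sum_{t\in\mathcal F_Q}F(t)\le\sum_{t\in\mathcal F_Q}\exp\Big(-cs\sum_{i<k}\|g^it\|^2\Big).
\]
Each $t\in\mathcal F_Q$ is determined by its first digits $t_0,\dots,t_k$. These are not all equal, since $t$ is at distance at least $1/(2Qg)$ from the multiples of $1/(g-1)$. Moreover $\|g^it\|\ge g^{-2}$ whenever $t_i\ne t_{i+1}$. With $c_1=c/(2g^4)$, the last sum is therefore at most
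\[
e^{-c_1s}g(1+ge^{-c_1s})^k\ll e^{-c_1s}Q^{1/4},
\]
provided $\kappa$ is small enough to make $s$ large. Hence \eqref{eq:farey} is $\ll B\exp(-c_2\sqrt{\log Y})$ for some $c_2>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prune}]
Put $\iota=(3\gamma-1)/2$ and $r=2+2/\iota$. A prime on a sum restricts it to $d\le Y^{\kappa/2}$ with $(d,q_0)=1$. By \cite[Lemma 4]{HBL}, for any $n,k\ge1$ there is a divisor $d\le n^{1/2^k}$ of $n$ with $\tau(n)\ll_k\tau(d)^{2^k}$. We apply this to the part of $n$ coprime to $q_0$. For some constant $C$ we get
\begin{equation}\label{eq:landreau}
\tau(n)^r\lessapprox\sideset{}{'}\sum_{d\mid n}\tau(d)^C\qquad(1\le n\le Y^2).
\end{equation}
We remove from $\cC$ the number $0$ and all multiples of
\begin{itemize}
\item any $d\mid q_0^\infty$ with $d>L^{3A}$;
\item any $q\le Y^\kappa$, coprime to $q_0$, which divides more than $2B/q$ elements of $\cC$;
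\item any $p\in\cP$ with $\sum_d'\tau(d)^CE(pd)>B/p$.
\end{itemize}
The first step removes $O(BL^{-A})$ elements by \eqref{eq:R1}. The second removes at most $2\sum_qE(q)\ll BL^{-A}$. The primes in the third step satisfy $\sum1/p\ll L^{-A}$ by \eqref{eq:R2}, and each divides at most $2B/p$ of the remaining elements. Let $\cC^*$ be what is left. The first bound in \eqref{eq:prune} is clear. By H\"older's inequality, the second follows from
\[
\sum_\mb\gcd(\mb)^{1+\iota}\lessapprox(B/p)^4\qquad\text{and}\qquad\sum_\mb\tau(|\det\mb|)^r\lessapprox(B/p)^4.
\]

Let $n(d)$ count the multiples of $d$ in $\cB$. The first sum is at most $\sum_dd^{1+\iota}n(d)^4$. For $d\le Y^{\kappa/2}$ the first two steps give $n(d)\lessapprox B/(pd)$, which is enough. By \eqref{eq:R1} and the divisor bound, the larger $d$ contribute
\[
\ll B^3Y^{-\iota\kappa/2}\sum_dn(d)\ll B^4Y^{-\iota\kappa/2+o(1)}.
\]
This is acceptable for $\eta<\iota\kappa/8$.

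For the second sum, let $m(d)$ be the largest number of elements of $\cB$ in a class modulo $d$. If $\cB$ is nonempty, the third step gives $\sum_d'\tau(d)^Cm(d)\lessapprox B/p$. Sorting by $f=(b_4,d)$, we see that $b_1b_4\equiv b_2b_3\ (d)$ has at most $|\cB|^2\sum_{f\mid d}m(f)m(d/f)$ solutions in $\cB$. By \eqref{eq:landreau} the second sum is then
\[
\lessapprox|\cB|^2\Big(\sideset{}{'}\sum_d\tau(d)^Cm(d)\Big)^2\lessapprox(B/p)^4.\qedhere
\]
\end{proof}

\section{The remainder term in the sieve}\label{sec:typeI}

Let $\rho(d)$ count the roots of $r^2+1\equiv0\ (d)$, and define $R_d$ by
\[
\sum_{d\mid n}a(n)=\frac{\rho(d)}d\sum_{\substack{\ell\in\cE\\(\ell,d)=1}}\frac{\varphi(\ell)}\ell I_\ell+R_d.
\]
We follow \cite[Section 3]{FI}. The main tool is the large sieve inequality of Fouvry and Iwaniec (see \cite[Lemma 3.2]{FI}): for any complex numbers $c_k$,
\begin{equation}\label{eq:LS}
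\sum_{d\le D}\ \sum_{r^2+1\equiv0\,(d)}\Big|\sum_{k\le K}c_ke\Big(\frac{rk}d\Big)\Big|^2\ll(D+K)\sum_{k\le K}|c_k|^2.
\end{equation}

\begin{lemma}\label{lem:typeI}
For $1\le D\le x$ we have $\sum_{d\le D}|R_d|\ll(DYB)^{1/2}x^{o(1)}$.
\end{lemma}

\begin{proof}
It is enough to treat $d\sim D$. If $(m,\ell)=1$ and $d\mid m^2+\ell^2$, then $(d,\ell)=1$ and $m\equiv r\ell\ (d)$ for one of the roots $r$. Let $F_\ell(t)=\Phi((t^2+\ell^2)/x)$. M\"obius inversion and Poisson summation give
\[
R_d=\sum_r\sum_{\substack{\ell\in\cE\\(\ell,d)=1}}\sum_{c\mid\ell}\frac{\mu(c)}{cd}\sum_{h\ne0}\widehat F_\ell\Big(\frac h{cd}\Big)e\Big(\frac{rh(\ell/c)}d\Big).
\]
For any fixed $\varepsilon>0$ we may truncate at $|h|\le x^\varepsilon cD/Y$. The factor $(cd)^{-1}\widehat F_\ell(h/cd)$ is $O(Y/cD)$, and its derivative in $d$ is $O(Y/cD^2)$. We remove its dependence on $d$ by partial summation, and detect $(\ell,d)=1$ by a sum over $f\mid(\ell,d)$. This leaves
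\[
\frac YD\sum_{c,f\le Y}\frac1c\sum_{\substack{d\sim D\\f\mid d}}\sum_r\Big|\sum_{\substack{\ell\in\cE\\c\mid\ell,\ f\mid\ell}}\ \sum_{0<|h|\le x^\varepsilon cD/Y}\xi(c,h,\ell)\,e\Big(\frac{rh(\ell/c)}d\Big)\Big|
\]
with bounded coefficients $\xi$. Let $n(c,f)$ be the number of $\ell$ in the inner sum, so that $\sum_{c,f}n(c,f)\ll Bx^\varepsilon$. We group terms by $k=h\ell/c\ll x^\varepsilon D$. By Cauchy--Schwarz, \eqref{eq:LS} and the divisor bound, the expression above is
\[
\ll x^{O(\varepsilon)}(DY)^{1/2}\sum_{c,f\le Y}\Big(\frac{n(c,f)}{cf}\Big)^{1/2}\ll x^{O(\varepsilon)}(DYB)^{1/2}.\qedhere
\]
\end{proof}

Put $W=\exp(\sqrt L)$, $V(z)=\prod_{p<z}(1-1/p)$, and $S_d(z)=\sum_na(dn)\one(n,z)$.

\begin{lemma}\label{lem:FL}
Fix a small $\varpi>0$, and let $W\le z\le x^\varpi$. Then
\[
\sum_{d\le x^{1-\theta}}\one(d,x^\varpi)\Big|S_d(z)-\frac{\rho(d)}d\cX V(z)\Big|\ll\big(\varpi^{-2}e^{-\delta L/\log z}+o(1)\big)\cX V(z).
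\]
\end{lemma}

\begin{proof}
We apply the fundamental lemma \cite[Chapter 6]{Opera} with weights of level $x^\delta$, using the same weights for every $\ell$. By Lemma \ref{lem:typeI} and \eqref{eq:delta}, the remainders total $O(YBx^{-\delta/3})$. For given $d$ and $\ell$ with $(d,\ell)=1$, the main term is $I_\ell\rho(d)/d$ times
\[
\frac{\varphi(\ell)}\ell\prod_{\substack{p<z\\p\nmid\ell}}\Big(1-\frac{1+\chi(p)}p\Big)=(1+o(1))\fS(\ell)V(z),
\]
with relative error $O(e^{-\delta L/\log z})$. The sum of $\rho(d)/d$ over our $d$ is $O(\varpi^{-2})$. For each $\ell$, the part with $(d,\ell)>1$ is $O(x^{-\varpi/2})$.
\end{proof}

\section{The main term in the sieve}\label{sec:sieve}

A bounded function $\alpha$ on $\Z^n$, supported on $|w|\ll X$, will be called \emph{balanced} if, for every fixed $C$,
\[
\widehat\alpha(\xi):=\sum_w\alpha(w)e(\xi\cdot w)\ll X^nL^{-\infty}
\]
whenever $\xi$ is within $L^C/X$ of a point of $q^{-1}\Z^n$ with $q\le L^C$. This is a condition of Siegel--Walfisz type. The following proposition is the heart of the paper. Its proof needs only $\gamma>1/3$.

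\begin{proposition}\label{prop:bilinear}
Suppose that $MN\asymp x$, $N\le M$, and
\begin{equation}\label{eq:range}
Y^{1+\delta}/B\le N\le B^5/Y^{1+\delta}.
\end{equation}
Let $\alpha(w)$ and $\beta(z)$ be bounded, and supported on primitive vectors with $|w|^2\sim M$ and $|z|^2\sim N$. If $\alpha$ is balanced, then
\[
\sum_w\sum_z\alpha(w)\beta(z)\one_\cE([w,z])\ll YBL^{-\infty}.
\]
\end{proposition}

In the rest of this section we assume the proposition and prove \eqref{eq:goal}. To count products of primes we subtract a sifted model from one of the coefficients, a device of Heath-Brown \cite{HB} that is also used in \cite{Mer1}.

\begin{lemma}\label{lem:products}
Let $1\le i<j$, and fix smooth functions $\phi_1,\dots,\phi_j$ with compact support in $(0,1)$. Suppose that $u_1+\dots+u_i\in[\theta-\delta,2-5\theta+\delta]$ on the support of $\prod_t\phi_t(u_t)$. Then
\[
\sum_{p_1,\dots,p_j}a(p_1\cdots p_j)\prod_{t=1}^j\phi_t\Big(\frac{\log p_t}L\Big)=\frac\cX L\Big(\int_{\sum u_t=1}\prod_{t=1}^j\frac{\phi_t(u_t)}{u_t}\,du_1\cdots du_{j-1}+o(1)\Big).
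\]
\end{lemma}

\begin{proof}
Write the sum as $\sum\alpha_0(n_1)\beta_0(n_2)a(n_1n_2)$, where $n_2=p_1\cdots p_i$. Let $\phi$ be the additive convolution of the functions $\phi_t(u)/u$ with $t>i$, and put
\[
\alpha_1(n)=\frac{\phi(\log n/L)}{LV(W)}\one(n,W).
\]
The functions $\alpha_0,\alpha_1,\beta_0$ are bounded. By Lemma \ref{lem:FL} with $z=W$,
\[
\sum_{n_1,n_2}\alpha_1(n_1)\beta_0(n_2)a(n_1n_2)=\frac\cX L\Big(\sum_n\frac{\beta_0(n)\rho(n)}n\phi\Big(1-\frac{\log n}L\Big)+o(1)\Big).
\]
The prime number theorem modulo $4$ turns this into the stated main term.

It remains to bound the contribution of $\alpha_0-\alpha_1$. A primitive $m+i\ell$ of odd norm $n_1n_2$ has exactly four factorizations $\overline wz$ with $|z|^2=n_2$, and $w,z$ are primitive. Conversely, suppose that $w,z$ are primitive and that a rational prime divides $\overline wz$. Then it divides $n_2$, so it exceeds $x^\varpi$ for some fixed small $\varpi>0$. It also divides $m$ and $\ell$, so there are only $O(YBx^{-\varpi+o(1)})$ such pairs. We may therefore sum over all primitive $w$ and $z$.

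We split into dyadic ranges and separate the variables in $\Phi(|wz|^2/x)$ by Mellin inversion, truncated at height $L$. By \eqref{eq:delta} and Proposition \ref{prop:bilinear}, it suffices to check that $(\alpha_0-\alpha_1)(|w|^2)|w|^{2it}$, restricted to primitive $w$ with $|w|^2\sim M$, is balanced uniformly for $|t|\le L$.

We use the Siegel--Walfisz theorem for $\Z[i]$ \cite{Mit}. It says that the Gaussian primes of norm at most $y$ are equidistributed, jointly in sectors and in reduced classes modulo $q\le(\log y)^C$, with error $O_C(y(\log y)^{-C})$. Let $\mathfrak B$ be a polar box in our annulus, let $q\le L^C$, and let $\varphi^*(q)=|(\Z[i]/q)^\times|$. Up to $O(ML^{-\infty})$, the sum of $\alpha_0(|w|^2)$ over the primitive $w\in\mathfrak B$ in a reduced class is then
\[
\frac4\pi\cdot\frac1{\varphi^*(q)L}\iint_{\mathfrak B}\phi\Big(\frac{\log|w|^2}L\Big)dw.
\]
The fundamental lemma gives the same formula for $\alpha_1$, with $4/\pi$ replaced by
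\[
\frac1{V(W)}\prod_{p<W}\Big(1-\frac1p\Big)\Big(1-\frac{\chi(p)}p\Big)=\frac4\pi+O(L^{-\infty});
\]
here the imprimitive $w$ number only $O(M/W)$. Both functions vanish on the other classes. Now cut the annulus into $L^{O(1)}$ polar boxes and classes, on each of which $|w|^{2it}e(\xi\cdot w)$ is constant to within a prescribed power of $1/L$. This proves that the difference is balanced.
\end{proof}

Call a function $f$, which may depend on $x$, \emph{accessible} if
\[
\sum_na(n)f(n)=\frac\cX x\sum_{n\sim x}f(n)+o\Big(\frac\cX L\Big).
\]
Let $\Omega$ be a finite union of polytopes, each defined by fixed strict or weak linear inequalities, whose closure lies in $\{u\in\mathbb R_{>0}^j:\sum u_t<1\}$. Define
\[
f_{\Omega,z}(n)=\sum_{(\log p_1,\dots,\log p_j)\in L\Omega}\one\Big(\frac n{p_1\cdots p_j},z\Big).
\]
The second part of the next lemma is a form of Harman's fundamental theorem \cite[Chapter 3]{Har}.

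\begin{lemma}\label{lem:harman}
\textup{(a)} If every point of $\Omega$ has a subsum of coordinates in $\cJ$, then $f_{\Omega,z}$ is accessible for $z=p_j$ and for $z=x^\nu$.

\textup{(b)} If $\sum u_t\le1-\theta$ on $\Omega$, then $f_{\Omega,x^\nu}$ is accessible. This includes $j=0$.
\end{lemma}

\begin{proof}
(a) We factor $n/(p_1\cdots p_j)$ into primes in nondecreasing order. This gives boundedly many sums over products of primes, with $(\log p_t/L)_t$ in polytopes whose boundaries meet the hyperplane $\sum u_t=1$ in a null set. On that hyperplane each point has a subsum in $[\theta,2-5\theta]$, after passing to the complement if necessary. We approximate the indicators of these polytopes from above and below by finite sums of products $\prod\phi_t$ with small supports. As $a(n)\ge0$, the claim follows from Lemma \ref{lem:products} and, on the side $n\sim x$, the prime number theorem.

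(b) Let $D=x^{5\theta-1}$ and $d_0=p_1\cdots p_j$. By (a) we may assume $d_0<D$. Fix a small $\varpi>0$. We apply Buchstab's identity
\[
\one(n,z)=\one(n,x^\varpi)-\sum_{x^\varpi\le q<z}\one(n/q,q)\qquad(q\text{ prime})
\]
repeatedly, extracting primes $x^\nu>q_1>q_2>\cdots$ and stopping once $d_0q_1\cdots q_t\ge D$. At that point $d_0q_1\cdots q_t\le Dx^\nu=x^{1-\theta}$, so the stopped terms are accessible by (a).

The other terms add up to $\sum_{d<D}c_d\one(n/d,x^\varpi)$, where $|c_d|\le\varpi^{-j}\one(d,x^\varpi)$. By Lemma \ref{lem:FL} and the fundamental lemma for $n\sim x$, the two sides in the definition of accessibility differ for this function by
\[
\cX V(x^\varpi)\sum_dc_d\frac{\rho(d)-1}d+O\Big(\big(\varpi^{-j-3}e^{-\delta/\varpi}+o(1)\big)\frac\cX L\Big).
\]
The sum over $d$ is $o(1)$, since $\rho(p)=1+\chi(p)$ and the primes in $c_d$ are restricted only by linear inequalities in their logarithms. Finally let $\varpi\to0$.
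\end{proof}

For $\nu\le\zeta\le1-\theta$, two applications of Buchstab's identity give
\begin{equation}\label{eq:buchstab}
\one(n,x^\zeta)=\one(n,x^\nu)-\sum_{x^\nu\le p<x^\zeta}\one\Big(\frac np,x^\nu\Big)+\sum_{x^\nu\le q<p<x^\zeta}\one\Big(\frac n{pq},q\Big).
\end{equation}
The first two terms are accessible. Write $p=x^u$ and $q=x^v$. If $\zeta<5\theta-1$, the part of the last sum with $u\in\cJ$ or $u+v\in\cJ$ is accessible too.

For the lower bound we take $\zeta$ slightly larger than $1/2$, so that the left side detects primes. We drop the remaining terms, which are nonnegative, and let $\zeta\to1/2$. The standard formula for their sum over $n\sim x$ gives
\begin{equation}\label{eq:cminus}
c_-(\theta)=1-\iint_{\substack{\nu\le v\le u\le1/2,\ u+2v\le1\\u\notin\cJ,\ u+v\notin\cJ}}\omega\Big(\frac{1-u-v}v\Big)\frac{du\,dv}{uv^2},
\end{equation}
where $\omega$ is Buchstab's function. If $\theta$ is near $3/10$ then $2\nu>\theta$. At each point of the region, either $u$ or $u+v$ then lies in the gap $(2-5\theta,5\theta-1)$. Thus $c_-(\theta)=1-O(\theta-\frac3{10})$.

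For the upper bound we take $\zeta=2-5\theta$. The remaining terms now have $v<u<\theta$, and we majorize them by $\one(n/pq,x^\nu)$. By Lemma \ref{lem:harman}(b) we obtain an accessible majorant of the primes. For $\theta$ near $3/10$ these terms have $u+v$ in the gap, so the majorant has sum $(1+O(\theta-\frac3{10})+o(1))x/L$ over $n\sim x$. This proves \eqref{eq:goal}, with $c_\pm(\theta)\to1$ as $\theta\to3/10$.

\section{The bilinear form: changes of variables}\label{sec:change}

We turn to Proposition \ref{prop:bilinear}. We may assume $|\alpha|,|\beta|\le1$. Let $T$ be an arbitrary fixed power of $L$. We shall bound the bilinear form by $O(YB/T^2)$. Until Section \ref{sec:endgame}, the exponent in $\lessapprox$ may depend on $T$.

We use three elementary facts. First, a lattice of rank two and covolume $\Delta$ that has two independent vectors of length at most $R$ has $O(R^2/\Delta)$ such vectors in all. Hence a rank two sublattice of $\Z^n$ contains
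\begin{equation}\label{eq:prim}
O(1+R^2/\Delta)
\end{equation}
primitive vectors of length at most $R$.

Second, there are $\lessapprox1$ elements of $\SL_2(\Z)$ of norm $\lessapprox1$.

Third, for a prime $p$ there are $p+1$ sublattices of $\Z^2$ of index $p$. A vector outside $p\Z^2$ lies in exactly one of them, and two such vectors $w,z$ lie in the same one if and only if $p\mid[w,z]$. For each of these lattices fix a reduced basis, written as a matrix $\ma$ of determinant $p$. Let $\cM_p$ be the set of these matrices with $\|\ma\|\le T\sqrt p$; they also satisfy $\|\ma^{-1}\|\le T/\sqrt p$. Each of the other lattices has a nonzero vector of length $O(\sqrt p/T)$, so there are $O(p/T^2)$ of them.

Assign to each $\ell\in\cE$ one of its prime factors in $\cP$. This writes $\cE$ as a disjoint union of sets $p\cB_p$, where $\cB_p$ satisfies \eqref{eq:prune} and consists of numbers $\asymp Y/p$. The bilinear form is $\sum_{p\in\cP}S_p$, with
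\[
S_p=\mathop{\sum\sum}_{[w,z]\in p\cB_p}\alpha(w)\beta(z).
\]
Fix $p$, and put
\[
K=Y^{\delta/10}\max\Big(1,\frac N{B^2}\Big),\qquad M_1=\frac{MK}p,\qquad N_1=\frac N{pK},\qquad B_1=\frac Bp.
\]
Since $p<Y^{\delta/10}$, it follows from \eqref{eq:range} that
\begin{equation}\label{eq:sizes}
N_1\le B_1^2,\qquad K^2M\ll Y^{1-\delta/2}B_1,\qquad p^2K\le pK^2\ll N.
\end{equation}
The last bound comes from the middle one and $B\ll Y$.

Let $\cK$ be the set of primes $k\sim K$. Take a term $(w,z)$ of $S_p$ and a prime $k\in\cK$. There are unique basis matrices $\ma$ and $\mc$, of determinants $p$ and $k$, such that
\[
w=\ma w',\qquad z=\ma\mc z'
\]
with $w',z'\in\Z^2$, and these vectors are primitive. Put $\tilde\mc=k\mc^{-1}$ and $w''=\tilde\mc w'$. Then
\[
[w'',z']=[w',\mc z']=[w,z]/p\in\cB_p.
\]

We average over $k$ and discard some terms. The content of $w''$ divides both $k$ and $[w,z]$, so for each $(w,z)$ the vector $w''$ is primitive for all but $O(1)$ primes $k$. Next, for each $k$ there are $O(pk/T^2)$ pairs $(\ma,\mc)$ outside $\cM_p\times\cM_k$. By \eqref{eq:prim} they account for $O(N/T^2)$ vectors $z$. Each $z$ occurs in $O(B_1\sqrt{M/N})$ terms of $S_p$, so both kinds of terms may be discarded at a cost of $O(YB_1/T^2)$.

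Let $\bT$ be the matrix with entries $\one_{\cB_p}([w'',z'])$, whose rows and columns are indexed by the primitive vectors with
\[
|w''|^2\le4T^4M_1,\qquad\tfrac12T^{-4}N_1\le|z'|^2\le2T^4N_1.
\]
From now on $\ma\in\cM_p$ and $\mc\in\bigcup_{k\in\cK}\cM_k$. For a row index $w''$, let $\alpha_{\ma,\mc}(w'')$ be $\alpha(\ma\tilde\mc^{-1}w'')$ if $w''\in\tilde\mc\Z^2$, and $0$ otherwise. We have shown that $S_p=S_p'+O(YB_1/T^2)$, where
\[
S_p'=\frac1{|\cK|}\sum_{\ma,\mc}\sum_{z'}\beta(\ma\mc z')\,(\bT^*\alpha_{\ma,\mc})(z').
\]
There are $O(N|\cK|)$ triples with $\beta(\ma\mc z')\ne0$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
|S_p'|^2\lessapprox\frac NK\tr(\bT\bT^*\bR),\qquad\bR=\sum_{\ma,\mc}\alpha_{\ma,\mc}\alpha_{\ma,\mc}^*.
\end{equation}

The diagonal of $\bT\bT^*$ is too large to be of use. We pass instead to $\bT^*\bT$, which has the same nonzero eigenvalues.

\begin{lemma}\label{lem:switch}
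Let $D$ be the largest diagonal entry of $\bT^*\bT$, and let $\bF$ be its off-diagonal part. Then $\tr(\bT\bT^*\bR)\le D\tr\bR+\|\bF\|_2\|\bR\|_2$.
\end{lemma}

\begin{proof}
Let $v_i$ be orthonormal eigenvectors of $\bT^*\bT$, with eigenvalues $\lambda_i$. Then $\lambda_i-D\le\langle\bF v_i,v_i\rangle$, so $\sum_i\max(\lambda_i-D,0)^2\le\|\bF\|_2^2$. Therefore $\bT\bT^*$ is the sum of a Hermitian matrix of operator norm at most $D$ and one of Hilbert--Schmidt norm at most $\|\bF\|_2$. Since $\bR$ is positive semidefinite, the lemma follows.
\end{proof}

The solutions $w''$ of $[w'',z']=b$ are spaced $|z'|$ apart on a line. Hence
\[
D\lessapprox B_1\sqrt{M_1/N_1}=B_1K\sqrt{M/N}.
\]
Also $\tr\bR\ll K^2M$, as there are $O(K^2)$ matrices $\mc$. By \eqref{eq:sizes}, \eqref{eq:CS} and Lemma \ref{lem:switch},
\begin{equation}\label{eq:afterswitch}
|S_p'|^2\lessapprox Y^{2-\delta/2}B_1^2+\frac NK\|\bF\|_2\|\bR\|_2.
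\end{equation}

\section{The bilinear form: two counting problems}\label{sec:norms}

We estimate the two norms in \eqref{eq:afterswitch}. The first involves only the set $\cB_p$, and the second only the coefficients $\alpha$.

\begin{lemma}\label{lem:F}
We have $\|\bF\|_2\lessapprox B_1^2$.
\end{lemma}

\begin{proof}
The square of the norm counts rows $w_1,w_2$ and columns $z_1\ne z_2$ with all four numbers $b_{ij}=[w_i,z_j]$ in $\cB_p$. The vectors are primitive and the $b_{ij}$ are positive, so $[z_1,z_2]\ne0$. Likewise $[w_1,w_2]\ne0$ unless $w_1=w_2$.

The matrix with columns $w_1/\sqrt{M_1}$ and $z_1/\sqrt{N_1}$ has entries $\lessapprox1$ and determinant $\asymp1$. An element of $\SL_2(\Z)$ carrying one of our quadruples to another therefore has norm $\lessapprox1$. So it suffices to count orbits under $\SL_2(\Z)$.

Suppose $w_1=w_2$, and fix $b_1=b_{11}$ and $b_2=b_{12}$. Each orbit has a representative with $w_1=(1,0)$, $z_j=(a_j,b_j)$ and $0\le a_1<b_1$. The determinant $a_1b_2-a_2b_1$ is a nonzero multiple of $d=\gcd(b_1,b_2)$ of size $\lessapprox N_1$. Each such value arises from $d$ pairs $(a_1,a_2)$. This case gives $\lessapprox N_1B_1^2\le B_1^4$ orbits.

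Suppose $w_1\ne w_2$, and fix $\mb=(b_{ij})$. Then $\mb=\mathsf w\mathsf z$, where $\mathsf z$ has columns $z_j$ and the rows of $\mathsf w$ are the linear forms $[w_i,\cdot]$. In particular $\mb$ is nonsingular. The orbit is determined by the sign of $\det\mathsf w$ and the lattice $\mathsf w\Z^2$, which lies between $\mb\Z^2$ and $\Z^2$. We have $\Z^2/\mb\Z^2\cong\Z/d\times\Z/d'$, with $d=\gcd(\mb)$ and $dd'=|\det\mb|$. This group has
\[
\sum_{i\mid d}\sum_{j\mid d'}\gcd(i,j)\le d\,\tau(|\det\mb|)^2
\]
subgroups. Summing over $\mb$ by \eqref{eq:prune} completes the proof.
\end{proof}

The denominator of $\sigma\in\SL_2(\mathbb Q)$ is the least $n\ge1$ for which $n\sigma$ is integral. Let $\Gamma_p$ be the set of $\sigma$ with denominator $p$ and $\|\sigma\|\le T^2$. Extend $\alpha$ by zero to $\mathbb Q^2$, and define
\[
c(\sigma)=\sum_w\alpha(\sigma w)\overline{\alpha(w)},\qquad C_p=\frac1{pM}\sum_{\sigma\in\Gamma_p}|c(\sigma)|.
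\]

\begin{lemma}\label{lem:R}
We have $\|\bR\|_2^2\lessapprox K^2M^2(p^{-1}+C_p)$.
\end{lemma}

\begin{proof}
For $u_1,u_2\in\Z^2$ put $\bR_0(u_1,u_2)=\sum_\ma\alpha(\ma u_1)\overline{\alpha(\ma u_2)}$, which is $O(p)$. Then
\[
\bR(w_1,w_2)=\sum_{\mc:\ w_1,w_2\in\tilde\mc\Z^2}\bR_0(\tilde\mc^{-1}w_1,\tilde\mc^{-1}w_2).
\]
If $\tilde\mc_1\Z^2=\tilde\mc_2\Z^2$, then $\mc_1\mc_2^{-1}$ lies in $\SL_2(\Z)$ and has norm at most $T^2$. As $w_1$ is primitive, each $k$ thus gives $\lessapprox1$ terms of the sum. If $w_1\ne\pm w_2$, then $k$ must divide the nonzero integer $[w_1,w_2]$, and there are $\lessapprox1$ terms altogether. We use Cauchy--Schwarz on these entries and the trivial bound on the others, obtaining
\[
\|\bR\|_2^2\lessapprox K^2\|\bR_0\|_2^2+M_1(Kp)^2.
\]
The last term is $O(K^2M^2/p)$ by \eqref{eq:sizes}. Next,
\[
\|\bR_0\|_2^2=\sum_{\ma_1,\ma_2}\Big|\sum_{u\in\Z^2}\alpha(\ma_2u)\overline{\alpha(\ma_1u)}\Big|^2,
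\]
and the inner sum is $O(M/p)$ by \eqref{eq:prim}. Let $\sigma=\ma_2\ma_1^{-1}$. There are $\lessapprox p$ pairs for which $\sigma$ is integral, and they contribute $\lessapprox M^2/p$. For the other pairs $\sigma\in\Gamma_p$. The lattice $\Z^2\cap\sigma^{-1}\Z^2$ is then a proper sublattice of $\Z^2$ containing $\ma_1\Z^2$, so it equals $\ma_1\Z^2$. Hence $\sigma$ determines the pair, and the inner sum is $c(\sigma)$. These pairs contribute $O(M^2C_p)$.
\end{proof}

Inserting the two lemmas in \eqref{eq:afterswitch}, we find
\[
S_p\ll\frac{YB}p\Big(T^{-2}+L^{O(1)}\big(Y^{-\delta/4}+p^{-1/4}+C_p^{1/4}\big)\Big).
\]
We sum over $p$, using $\sum_{p\in\cP}1/p\ll1$ and H\"older's inequality. Proposition \ref{prop:bilinear} is thereby reduced to $\sum_{p\in\cP}C_p/p\ll L^{-\infty}$, and so to the following statement, which no longer involves $\cC$.

\begin{proposition}\label{prop:corr}
If $\frac12Y^{\eta_1}\le P_1\le Y^\eta$, then
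\[
\Sigma:=\sum_{p\sim P_1}\sum_{\sigma\in\Gamma_p}|c(\sigma)|\ll P_1^2ML^{-\infty}.
\]
\end{proposition}

\section{From one prime to many}\label{sec:power}

The average in Proposition \ref{prop:corr} is over rather few matrices. We lengthen it by multiplying the matrices together, and then view $c(\sigma)$ as a sum over the graph of $\sigma$.

Equip $\Z^4=\Z^2\times\Z^2$ with the alternating form
\[
\{(w,w'),(z,z')\}=[w,z]-[w',z'].
\]
An \emph{isotropic lattice} is a sublattice of $\Z^4$ of rank two, not necessarily primitive, on which this form vanishes. For a function $G$ on $\Z^4$ we write $G(\fL)=\sum_{v\in\fL}G(v)$.

\begin{proposition}\label{prop:planes}
Let $\log X\asymp L$, $X^{1/100}\le H\le X^{1/10}$, and $Q=X^2/H$. Let $G$ be a balanced function on $\Z^4$ with $|G|\le1$, supported on primitive vectors with $X/2\le|v|\le X$. Then
\[
\sum_{\substack{\fL\text{ isotropic}\\\det\fL\le Q}}|G(\fL)|\ll Q^2X^2L^{-\infty}.
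\]
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{prop:corr}]
If $\sigma$ has denominator $n$, then $n\sigma$ has elementary divisors $1$ and $n^2$. So $\Z^2\cap\sigma^{-1}\Z^2$ has index $n$ in both $\Z^2$ and $\sigma^{-1}\Z^2$.

We work with square-summable functions on the primitive vectors of $\Z^2$. Let $(\bU_\sigma f)(w)$ be $f(\sigma w)$ if $\sigma w$ is a primitive integer vector, and $0$ otherwise. Put
\[
\bU_p=\sum_{\substack{\sigma\in\Gamma_p\\c(\sigma)\ne0}}\frac{\overline{c(\sigma)}}{|c(\sigma)|}\bU_\sigma,\qquad\bU=\sum_{p\sim P_1}\bU_p.
\]
The set $\Gamma_p$ is closed under inversion and $c(\sigma^{-1})=\overline{c(\sigma)}$, so these operators are self-adjoint. Moreover $\Sigma=\langle\bU\alpha,\alpha\rangle$.

If $w$ is primitive, $\sigma\in\Gamma_p$ and $\sigma w\in\Z^2$, then $\Z^2\cap\sigma^{-1}\Z^2$ is the lattice of index $p$ through $w$. This leaves at most $p+1$ choices for $\sigma^{-1}\Z^2$, and hence $\lessapprox p$ choices for $\sigma$. By Schur's test, $\|\bU_p\|\lessapprox p$.

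Let $X=2\sqrt M$. Since $(2P_1T^2)^2\le X^{1/50}$, there is an even $r\ll1$ such that $Q=2(2P_1T^2)^r$ is in the range of Proposition \ref{prop:planes}. By the spectral theorem and Jensen's inequality,
\[
\Sigma^r\ll M^{r-1}\langle\bU^r\alpha,\alpha\rangle.
\]
We expand $\bU^r$. The products $\bU_{p_1}\cdots\bU_{p_r}$ with a repeated prime contribute $\lessapprox P_1^{2r-1}M$ to the inner product.

Suppose the $p_i$ are distinct, let $\sigma_i\in\Gamma_{p_i}$, and put $\sigma=\sigma_r\cdots\sigma_1$. Then $\sigma$ has denominator $n=p_1\cdots p_r$ and norm at most $T^{2r}$. For any $i$ and any prime $q$, one of $\sigma_i\cdots\sigma_1$ and $\sigma_r\cdots\sigma_{i+1}$ lies in $\SL_2(\Z_q)$. So if $w$ and $\sigma w$ are primitive, all the intermediate vectors are primitive. This shows that
\[
\langle\bU_{\sigma_1}\cdots\bU_{\sigma_r}\alpha,\alpha\rangle=c(\sigma).
\]
If also $\sigma=\sigma_r'\cdots\sigma_1'$ with the same ordered primes, then $\sigma_1'\sigma_1^{-1}$ is integral at every prime. Thus there are $\lessapprox1$ choices for $\sigma_1'$. By induction, each $\sigma$ arises $\lessapprox1$ times.

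The lattice $\fL_\sigma=\{(w,\sigma w):w\in\Z^2\cap\sigma^{-1}\Z^2\}$ is isotropic and determines $\sigma$. Its covolume is $n(\|\sigma\|+\|\sigma\|^{-1})\le Q$. Finally $c(\sigma)=G(\fL_\sigma)$, where $G(w,w')=\overline{\alpha(w)}\alpha(w')$ satisfies the hypotheses of Proposition \ref{prop:planes}. Therefore $\langle\bU^r\alpha,\alpha\rangle\ll P_1^{2r}ML^{-\infty}$, as required.
\end{proof}

\section{Isotropic lattices and endgame}\label{sec:endgame}

It remains to prove Proposition \ref{prop:planes}. We begin with some counting. For independent $v,y\in\Z^4$, let $\hgt(v,y)$ be the covolume of $\Z^4\cap(\mathbb Rv+\mathbb Ry)$.

\begin{lemma}\label{lem:count}
Let $1\le R\le X^{O(1)}$ and $1\le Z\le X$.

\textup{(a)} There are $O(R^3L)$ isotropic lattices of covolume at most $R$.

\textup{(b)} There are $O(R^2X^2Z^2L)$ independent pairs $v,y\in\Z^4$ with $|v|\ll X$, $|y|\ll Z$ and $R\le\hgt(v,y)<2R$.
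\end{lemma}

\begin{proof}
A primitive lattice of rank two is determined by its Pl\"ucker vector $(x_{ij})$. The length of this vector is the covolume, and $x_{13}x_{24}-x_{14}x_{23}=x_{12}x_{34}$. For given $x_{12}$ and $x_{34}$ there are $O(R^2L)$ solutions of size at most $R$, since by Cauchy--Schwarz the count is largest when the right side is zero. So there are $O(R^4L)$ primitive lattices of covolume at most $R$. The isotropic ones have $x_{12}=x_{34}$, and number $O(R^3L)$. A lattice of rank two has $O(d^{3/2})$ sublattices of index $d$, and summing over $d$ gives (a).

For (b), each primitive lattice $\fL$ that occurs contains $O(X^2/R)$ vectors $v$. It thus suffices to show that there are $O(R^3Z^2L)$ pairs $(y,\fL)$. If $R\le Z$, each of the $O(R^4L)$ lattices contains $O(Z^2/R+Z)=O(Z^2/R)$ vectors $y$.

If $R>Z$, write $y$ as a multiple of a primitive vector $y_0$. The projection of $\Z^4$ orthogonal to $y_0$ has covolume $1/|y_0|$ and is generated by vectors of length at most $1$. The lattice $\fL$ is determined by a vector of length less than $2R/|y_0|$ in this projection. As $R/|y_0|\gg1$, there are $O(R^3/|y_0|^2)$ such vectors. The number of pairs is therefore $\ll\sum_{|y_0|\ll Z}ZR^3|y_0|^{-3}\ll R^3Z^2$.
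\end{proof}

Let $T$ now denote a new, arbitrary fixed power of $L$. In this section the exponents in $L^{O(1)}$ are absolute. Put
\[
J=\lceil T^{25}\rceil,\qquad Z=\frac X{HJ^2}=\frac Q{XJ^2},\qquad\phi(t)=\max(2-t,0).
\]
By Cauchy--Schwarz and Lemma \ref{lem:count}(a), it suffices to prove
\begin{equation}\label{eq:variance}
\mathcal S:=\sum_{\fL\text{ isotropic}}\phi\Big(\frac{\det\fL}Q\Big)|G(\fL)|^2\ll\frac{QX^4L^{O(1)}}T.
\end{equation}

Expand the square as a sum of $\overline{G(u)}G(v)$ over $u,v\in\fL$. Throughout, $u$ lies in the support of $G$. By \eqref{eq:prim} and Lemma \ref{lem:count}(a), the number of pairs $(u,\fL)$ with $u\in\fL$ and $\det\fL\le3Q$ is
\begin{equation}\label{eq:incid}
O(Q^2X^2L)=O(QX^4L/H).
\end{equation}
This disposes of the terms $v=\pm u$. For the other terms let $h$ be the index of $\Z u+\Z v$ in $\fL$, so that $\det\fL=|u\wedge v|/h$. Given $u$, $\fL$ and $h$, there are $O(1)$ choices of $v$ with $|v|\le X$, because $|u|\ge X/2$. So \eqref{eq:incid} also bounds the number of terms for each $h$, and those with $h<H/T$ are acceptable. If $h>HT$ then $\det\fL<Q/T$. These terms number
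\[
\ll\sum_{\det\fL<Q/T}\frac{X^4}{(\det\fL)^2}\ll\frac{QX^4L}T.
\]
From now on $h$ runs over $[H/T,HT]$.

Let $u^\perp=\{y\in\Z^4:\{u,y\}=0\}$. Since $u$ is primitive, we have $\fL=\Z u+\Z v_0$ and $v=au+hv_0$ for some $v_0\in u^\perp$ and $a\in\Z$. Conversely, each $v\in\Z u+hu^\perp$ outside $\Z u$ arises from exactly one $\fL$. The multiples of $u$ give only $O(X^4)$ terms for each $h$. Hence, with an acceptable error, $\mathcal S$ equals
\[
\sum_h\sum_u\overline{G(u)}\sum_{v\in\Z u+hu^\perp}G(v)\,\phi\Big(\frac{|u\wedge v|}{hQ}\Big).
\]

We find cancellation by shifting $v$, in the manner of van der Corput. By the pigeonhole principle there are $\gg Z^3/X$ nonzero $y\in u^\perp$ with $|y|_\infty\le Z$. We replace $v$ by $v+jhy$, and average over these $y$ and over $1\le j\le J$. The shift has length at most $2XT/J\le X$, and it changes the argument of $\phi$ by at most $2/J$. By \eqref{eq:incid} we may remove it from $\phi$ at a cost of $O(QX^4LT/J)$. Thus
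\begin{equation}\label{eq:shifted}
\mathcal S\ll\frac{QX^4L}T+\frac X{Z^3}\sum_h\sum_v\sum_{0<|y|_\infty\le Z}\mathcal N_h(v,y)|\Psi_h(v,y)|,
\end{equation}
where
\[
\Psi_h(v,y)=\frac1J\sum_{j=1}^JG(v+jhy),\qquad\mathcal N_h(v,y)=\#\{u:y\in u^\perp,\ v\in\Z u+hu^\perp\}.
\]

Consider a nonzero term of \eqref{eq:shifted}. Then $|v|\le2X$ and $h\mid\{v,y\}$. Some $v+jhy$ is primitive and longer than $y$. Hence $v$ and $y$ are independent, and the content of $v$ is coprime to $h$. It follows that every $u$ counted by $\mathcal N_h(v,y)$ is congruent modulo $h$ to a multiple of $v$, so any two of them satisfy $h\mid u_1\wedge u_2$. They all lie in the primitive lattice $v^\perp\cap y^\perp$. This lattice has covolume $\hgt(v,y)$, since our form differs from the dot product by a signed permutation of coordinates. If the vectors $u$ are not all proportional, they generate a sublattice of index divisible by $h$. So \eqref{eq:prim} gives
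\[
\mathcal N_h(v,y)\ll1+\frac{X^2}{h\hgt(v,y)}\ll TJ^2\Theta(v,y),\qquad\Theta(v,y):=\frac{XZ}{\hgt(v,y)}\gg1.
\]
Put $\Theta=0$ for dependent pairs, and let $\mathbb E$ denote the average over $|v|_\infty\le2X$ and $|y|_\infty\le Z$. As $XZJ^2=Q$, the last term of \eqref{eq:shifted} is
\begin{equation}\label{eq:Xi}
\ll TQX^4\,\mathbb E(\Theta\Xi),\qquad\Xi=\sum_{h\mid\{v,y\}}|\Psi_h(v,y)|.
\end{equation}

Lemma \ref{lem:count}(b) gives $\mathbb E\Theta^{3/2}\ll L$. Let $t(v,y)$ be the number of terms in $\Xi$. For $q\le Z$, the proportion of pairs with $q\mid\{v,y\}$ is $\ll q^{-1}\sum_{d\mid q}d^{-3}\ll1/q$. Since $(HT)^5\le Z$, we obtain $\mathbb Et^5\ll\sum_{q\le Z}\tau(q)^5/q\ll L^{O(1)}$. Also $\Xi^3\le t^{5/2}(\sum_{h\mid\{v,y\}}|\Psi_h|^2)^{1/2}$. H\"older's inequality therefore yields
\begin{equation}\label{eq:holder}
\mathbb E(\Theta\Xi)\ll L^{O(1)}\Big(\mathbb E\sum_{h\mid\{v,y\}}|\Psi_h(v,y)|^2\Big)^{1/6}.
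\end{equation}
We have not yet used that $G$ is balanced. We do so now.

\begin{lemma}\label{lem:fourier}
We have $\mathbb E\sum_{h\mid\{v,y\}}|\Psi_h(v,y)|^2\ll L(T/J)^{1/2}$.
\end{lemma}

\begin{proof}
We extend $v$ to all of $\Z^4$ and expand the square. The value of $\{v,y\}$ does not change when a multiple of $y$ is added to $v$. So we must estimate the average over $j,j'\le J$ of
\[
\mathcal T_s=\frac1{X^4Z^4}\sum_h\sum_v\overline{G(v)}\sum_{\substack{|y|_\infty\le Z\\h\mid\{v,y\}}}G(v+shy),\qquad s=j-j'.
\]
Here $v$ is primitive, so $y$ lies in one of $h^3$ classes modulo $h$. In particular $\mathcal T_0\ll L$, and the terms $j=j'$ contribute $O(L/J)$.

Let $s\ne0$. Write $y=y_0+hy_1$ with $y_0\in[0,h)^4$. We may take the range of $y_1$ to be $|y_1|_\infty\le Z/h$, with an error $O(HT/Z)$ in $\mathcal T_s$. Put $v'=v+shy_0$. Since $v'\equiv v\ (h)$, each $v'$ comes from at most $h^3$ pairs $(v,y_0)$. Apart from the error just mentioned,
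\[
|\mathcal T_s|\le\frac1{X^4Z^4}\sum_hh^3\sum_{|v'|\le2X}\Big|\sum_{y_1}G(v'+sh^2y_1)\Big|.
\]
Let $D_h(\xi)$ be the average of $e(sh^2\xi\cdot y_1)$ over $y_1$. By Cauchy--Schwarz and Parseval, the right side is
\[
\ll\frac1{X^2}\sum_h\frac1h\Big(\int_{[0,1]^4}|\widehat G|^2|D_h|^2\Big)^{1/2}\ll\frac{T^{1/2}}{X^2}\Big(\int_{[0,1]^4}|\widehat G(\xi)|^2\,\frac1H\sum_h|D_h(\xi)|^2\,d\xi\Big)^{1/2}.
\]
It suffices to show that the last integral is $O(X^4/J)$.

Call $\xi$ major if $|D_h(\xi)|\ge1/J$ for at least $H/J$ values of $h$. At all other points $H^{-1}\sum_h|D_h(\xi)|^2\ll1/J$, so they contribute $O(X^4/J)$ by Parseval.

Let $\xi$ be major, and let $\xi_i$ be one of its coordinates. For each of the $h$ in question we have $\|sh^2\xi_i\|\ll Jh/Z$. Thus $\xi_i$ is within $O(TJ^3/X)$ of a fraction with denominator $|s|h^2$. Distinct fractions of this kind differ by at least $J^{-2}(HT)^{-4}\ge X^{-1/2}$, so the fraction is the same for all these $h$. Let $q$ be its reduced denominator. The condition $q\mid sh^2$ forces $h$ to be a multiple of a fixed integer of size at least $(q/|s|)^{1/2}$. It holds for at least $H/J$ values of $h\le HT$, and therefore $q\le|s|(JT)^2\le J^4$.

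So every major $\xi$ is within $O(J^4/X)$ of a rational point of denominator at most $J^{16}$. These $\xi$ form a set of measure $J^{O(1)}X^{-4}$. On this set $\widehat G(\xi)\ll X^4L^{-\infty}$, because $G$ is balanced. Its contribution to the integral is $O(X^4L^{-\infty})$.
\end{proof}

By \eqref{eq:holder} and Lemma \ref{lem:fourier}, the quantity in \eqref{eq:Xi} is
\[
\ll TQX^4L^{O(1)}(T/J)^{1/12}\ll QX^4L^{O(1)}/T.
\]
This proves \eqref{eq:variance}. Propositions \ref{prop:planes}, \ref{prop:corr} and \ref{prop:bilinear} follow, and the proof of Theorem \ref{thm:main} is complete.

\section{Modifications for Theorem \ref{thm:lower}}\label{sec:lower}

For Theorem \ref{thm:lower} and the second case of Theorem \ref{thm:general}, we must show that $c_-(\theta)>0.11$ near $\theta=5/16$. The integral in \eqref{eq:cminus} is continuous in $\theta$, so we set $\theta=5/16$.

Write $(u,v)=(s,t)/16$. The region is given by $2\le t\le s\le8$ and $s+2t\le16$, with neither $s$ nor $s+t$ in $[5,7]\cup[9,11]$. The integrand becomes
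\[
\frac{16}{st^2}\,\omega\Big(\frac{16-s-t}t\Big).
\]
Recall that $\omega(y)=1/y$ for $1\le y\le2$, and that $\omega(y)\le0.57$ for $y\ge2$. In particular $\omega(y)\le9/14$ for $y\ge14/9$. The region has three parts.

The first is the triangle $s+t<5$. It has area $1/4$, and on it $st^2\ge8$. It contributes at most $9/28<0.322$.

The second has $s<5$ and $7<s+t<9$. Here the argument of $\omega$ exceeds $14/9$, so the contribution is at most
\[
\frac{72}7\int_{7/2}^5\int_{7-s}^s\frac{dt\,ds}{st^2}=\frac{72}7\Big(\frac17\log\frac52-\frac3{35}\Big)<0.465.
\]

The third has $s>7$ and $s+t>11$. It is the quadrilateral with vertices $(7,4)$, $(7,\frac92)$, $(8,4)$ and $(8,3)$, and has area $3/4$. Here the argument of $\omega$ lies in $[1,2]$, so the integrand is $16/(st(16-s-t))$. The denominator is log-concave, and its least value at a vertex is $120$. This part contributes at most $1/10$.

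Altogether $c_-(5/16)>1-0.322-0.465-0.1>0.11$. This completes the proofs of Theorems \ref{thm:lower} and \ref{thm:general}.

\end{document}
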